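\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wM}{\widetilde{\mathcal M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[The random Akemann--Ostrand property]{A covering estimate and the random Akemann--Ostrand property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the covering numbers of the matricial approximants of vectors that are singular with respect to the coarse correspondence. Together with a rotation argument, this proves the random Akemann--Ostrand conjecture of Hayes, Jekel and Kunnawalkam Elayavalli: almost surely, the embedding of $\mc L(\mb F_r)$ into a matrix ultraproduct given by Haar unitaries has a weakly coarse orthocomplement. We prove two stronger statements. The first is a relative version for $\mc P*\mc L(\mb F_r)$, with $\mc P$ any separable Connes embeddable algebra. The second removes the operator norm cutoff from the conjecture. As a consequence, left and right multiplication by the same $r\geq2$ Haar unitaries converge strongly to the two-sided regular representation of $\mb F_r$.
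\end{abstract}
\maketitle

\section{Introduction}\label{s1}

C. Akemann and P. Ostrand proved (\cite{AO}) that the action of $C_r^*(\mb F_r)$ on both sides of $\ell^2(\mb F_r)$ becomes continuous for the minimal tensor norm once the compact operators are factored out. C. Ding and J. Peterson gave this property a von Neumann algebraic form (\cite[Theorem 7.20]{DP}): the orthocomplement of $\mc L(\mb F_r)$ in its ultrapower is weakly contained in the coarse correspondence.

D. Voiculescu's asymptotic freeness theorem (\cite{V1}) embeds $\mc L(\mb F_r)$ in a different ultraproduct, that of the matrix algebras, by means of independent Haar unitaries $U=(U_1,\ldots,U_r)$. An element $T=\sum_ja_j\otimes b_j$ of $\mb C[\mb F_r]\otimes\mb C[\mb F_r]^o$ then acts on $n\times n$ matrices by
$$T(U)Z=\sum_ja_j(U)Zb_j(U).$$
U. Haagerup and S. Thorbj\o rnsen (\cite{HT}) and B. Collins and C. Male (\cite{CM}) settled the limit of the norm for one-sided multiplication. Two genuinely two-sided cases are also understood. When $T$ is a combination of conjugations $g\otimes g^{-1}$, the answer is due to C. Bordenave and B. Collins (\cite{BC1}), after work of M. Hastings and G. Pisier on quantum expanders (\cite{Has}, \cite{Pis}). The case in which the $a_j$ and the $b_j$ involve disjoint sets of generators was singled out by B. Hayes, who showed (\cite{H2}) that it implies the Peterson--Thom conjecture (\cite{PT}). It was solved in \cite{BeC}, \cite{BC2}, and again in \cite{MS}, \cite{CGH}, \cite{Par}.

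For general $T$, the eigenvectors of $T$ in $\ell^2(\mb F_r)$ can produce eigenvalues of $T(U)$ beyond the minimal norm $\|T\|_{\min}$. B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli conjectured (\cite[Conjecture 1.1]{HJK2}) that there is no other obstruction. Precisely, let $V_D$ be the span of the words of length at most $D$ in $U$. The conjecture states that almost surely, for every $R>0$,
\begin{equation}\label{conj}
\inf_D\,\limsup_{n\to\infty}\ \sup_{\substack{\|Z\|_2\leq1,\ \|Z\|\leq R\\ Z\perp V_D}}\|T(U)Z\|_2\leq\|T\|_{\min}.
\end{equation}
They showed that this is equivalent to weak coarseness of the orthocomplement of the random embedding, and called it the random Akemann--Ostrand property.

Our approach comes from free entropy. Continuing the work of D. Voiculescu (\cite{V2}), M. Stefan (\cite{St}) turned a hypothesis on a correspondence into a volume estimate. Approximate relations in the correspondence confine the matricial microstates to thin neighborhoods of the ranges of linear maps of small rank, and nets measure these neighborhoods. B. Hayes later used a count of this kind for vectors that are singular with respect to the coarse correspondence (\cite[Theorem 3.8]{H1}). We apply it to the vectors that would violate (\ref{conj}). There are only $e^{o(n^2)}$ of them at any fixed precision, so an independent Gaussian matrix behaves freely with respect to all of them at once (Lemma \ref{l2}). A similar use of nets and concentration appears in \cite{JK}.

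We then rotate a Gaussian tuple $X$ into an independent copy $S$. At each moment the velocity is independent of the position. By the covering estimate, a step of length $\beta$ lowers an outlying spectral value by only $O(\beta^2)$. An outlier of $X$ therefore survives the whole rotation, inside the correspondence generated by the original vector. That vector is independent of $S$, and this leaves no room for an outlier at the end. The rotation is the malleable deformation used by S. Popa (\cite{Po}). Gaussian interpolation has been applied to norms of random matrices before, through traces of smooth functions (\cite{CGP}, \cite{BBH}). Here we follow one vector and project it again after every step, as in the quantum Zeno effect (\cite{MiS}).

We obtain (Theorem \ref{t1}) a relative Akemann--Ostrand property for the random embedding of $\mc P*\mc L(\mb F_r)$, with no exactness assumption on $\mc P$. Its proof uses no strong convergence theorem beyond the norm bound for one Gaussian matrix. A second count, based on \cite{HT}, handles matrices of unbounded operator norm (Theorem \ref{t2}). It follows (Theorem \ref{t3}) that (\ref{conj}) holds even with $R=\infty$, and that the outliers of $T(U)$ are those of $T$ on $\ell^2(\mb F_r)$, with the same multiplicities. Finally (Corollary \ref{c1}), subalgebras of $\mc P*\mc L(\mb F_r)$ with vanishing $1$-bounded entropy are amenable relative to $\mc P$. We do not address the second conjecture of \cite{HJK2}, on existential embeddings.

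\section{Notations}\label{s2}

The von Neumann algebras $\mc M$, $\mc N$, $\mc P$ carry a faithful normal tracial state $\tau$, and $E_{\mc P}$ is the trace-preserving conditional expectation onto $\mc P$. We write $M_n$ for the $n\times n$ matrices, $\tau_n$ for their normalized trace, and $\|\cdot\|_2$ for the norm of $\la Z,Z'\ra=\tau_n(Z'^*Z)$. For a free ultrafilter $\omega$ on $\mb N$, let $\mc Q=\prod_\omega M_n$ be the tracial ultraproduct and let $H_\omega$ be the Hilbert space ultraproduct of the spaces $L^2(M_n)$. Sequences of matrices that are bounded in operator norm act on both sides of $H_\omega$ and preserve the subspace $L^2(\mc Q)$. A polynomial is called rational if its coefficients lie in $\mb Q[i]$.

\subsection{Correspondences}

An element $T=\sum_ja_j\otimes b_j$ of the algebraic tensor product $\mc M\odot\mc M^o$ acts on an $\mc M$-correspondence $H$ by $T\xi=\sum_ja_j\xi b_j$. We denote its norm there by $\|T\|_H$. One says that $H$ is weakly contained in $H'$ if $\|T\|_H\leq\|T\|_{H'}$ for all $T$. On the coarse correspondence $L^2(\mc M)\otimes L^2(\mc M)$ the norm is $\|T\|_{\min}$, and we put $\|T\|_2=\|T(1\otimes1)\|$.

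If $\mc P\subset\mc M$ and $K$ is a $\mc P$-correspondence, the induced correspondence is
$$\Ind(K)=L^2(\mc M)\otimes_{\mc P}K\otimes_{\mc P}L^2(\mc M).$$
An $\mc M$-correspondence generated by a $\mc P$-subcorrespondence $K$ is isomorphic to $\Ind(K)$ provided that
\begin{equation}\label{ind}
\la a\eta b,\eta'\ra=\la E_{\mc P}(a)\eta E_{\mc P}(b),\eta'\ra\qquad\forall a,b\in\mc M\ \ \forall\eta,\eta'\in K.
\end{equation}
Let $\|T\|_{\mc P}=\sup_K\|T\|_{\Ind(K)}$. One $K$ attains this supremum for all $T$, namely the direct sum of all cyclic $\mc P$-correspondences. The coarse correspondence is induced, so $\|T\|_{\min}\leq\|T\|_{\mc P}$, with equality if $\mc P=\mb C$.

Suppose that $\mc M\subset\mc Q$, and let $\mc R$ be the von Neumann algebra generated by $\mc M\odot\mc M^o$ on $L^2(\mc Q)\oplus(L^2(\mc M)\otimes L^2(\mc M))$. Let $e\in\mc R$ be the central support of the projection onto the second summand. The range of $e$ embeds in a multiple of the coarse correspondence. A vector $\xi\in L^2(\mc Q)$ is \emph{singular} for $\mc M$ if $e\xi=0$. Since $e\in\mc R$, every subcorrespondence of $L^2(\mc Q)$ is the direct sum of its singular part and a part contained in the range of $e$.

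Kaplansky's density theorem, applied to $1-e$, gives the following. If $\xi$ is singular and $\mc A\subset\mc M$ is a weakly dense unital $*$-subalgebra, then for every $\delta>0$ there is $B\in\mc A\odot\mc A^o$ with
\begin{equation}\label{sing}
\|B\|_{L^2(\mc Q)}<1,\qquad\|B\xi-\xi\|_2<\delta,\qquad\|B\|_2<\delta.
\end{equation}

\subsection{Random matrices}

Fix an integer $r\geq1$. Let $\mc P$ be generated by a countable family $y$ of self-adjoint contractions, and let $Y^{(n)}$ be families of self-adjoint contractions in $M_n$ that converge in distribution to $y$. Such families exist whenever $\mc P$ is Connes embeddable and has separable predual. The case $\mc P=\mb C$ corresponds to empty $y$. Let $x$ and $s$ be standard semicircular $r$-tuples, with $\mc P$, $x$, $s$ free, and put
$$\mc M=\mc P*\{x\}''\cong\mc P*\mc L(\mb F_r),\qquad\wM=\mc M*\{s\}''.$$
A \emph{two-sided polynomial} is an element of $\mb C\la y,x\ra\odot\mb C\la y,x\ra^o$.

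Let $X^{(n)}$ and $S^{(n)}$, $n\geq1$, be $r$-tuples of GUE matrices, all independent, each with density proportional to $\exp(-n^2\|\cdot\|_2^2/2)$. We usually drop the index $n$. In a formula about matrices, polynomials are evaluated at $(Y,X,S)$. We write $\|X\|=\max_i\|X_i\|$, and we call the sequence $X$ \emph{regular} if $\limsup_n\|X\|\leq2$ and $(Y,X)$ converges in distribution to $(y,x)$.

We use the following standard facts (\cite{V1}, \cite{AGZ}). Almost every $X$ is regular. If $X$ is regular, then for almost every $S$ one has $\limsup_n\|S\|\leq2$ and $(Y,X,S)\to(y,x,s)$ in distribution. Every $\omega$ then gives inclusions $\mc M\subset\wM\subset\mc Q$. The probability that $\|S\|>3$ is exponentially small in $n$, and the moments of $\|S\|$ are bounded in $n$. If a real function $F$ is $L$-Lipschitz for $\|\cdot\|_2$, then
\begin{equation}\label{conc}
\mb P\big(F(S)-\mb EF(S)\geq t\big)\leq\exp(-n^2t^2/2L^2).
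\end{equation}
The cutoff $g(t)=\max(-3,\min(t,3))$ acts on self-adjoint matrices as a $1$-Lipschitz map for $\|\cdot\|_2$.

Put $X_\theta=\cos\theta\,X+\sin\theta\,S$. The pair $(X_\theta,X_{\theta+\pi/2})$ has the same law as $(X,S)$. Let $\alpha_\theta$ be the automorphism of $\wM$ that fixes $\mc P$ and satisfies
$$\alpha_\theta(x)=\cos\theta\,x+\sin\theta\,s,\qquad\alpha_\theta(s)=-\sin\theta\,x+\cos\theta\,s,$$
and let $\mc M_\theta=\alpha_\theta(\mc M)$. For $0\leq\theta<\pi/2$ and $e^{-t}=\cos\theta$, the map $\phi_t=E_{\mc M}\circ\alpha_\theta|_{\mc M}$ is the free product of $\id_{\mc P}$ with the free Ornstein--Uhlenbeck semigroup. Thus the $\phi_t$ are normal unital completely positive maps, $\phi_t\phi_{t'}=\phi_{t+t'}$, and $t\mapsto\phi_t(a)$ is strongly continuous.

We have $\wM=\mc M_\theta*_{\mc P}\mc M_{\theta+\pi/2}$. Let $W_\theta$ be the span of $\mc M_{\theta+\pi/2}$ and of the reduced words whose first letter lies in $\mc M_{\theta+\pi/2}\ominus\mc P$. Then
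\begin{equation}\label{dec}
L^2(\wM)\cong L^2(\mc M_\theta)\otimes_{\mc P}\overline{W_\theta}
\end{equation}
as $\mc M_\theta$-$\mc M_{\theta+\pi/2}$ correspondences.

\section{The covering estimate}\label{s3}

Lemma \ref{l1} describes how an independent Gaussian tuple acts on one fixed matrix. The covering estimate of Lemma \ref{l2} extends this description to all singular vectors simultaneously, including those that depend on $S$. Lemma \ref{l3} is its counterpart for matrices with no bound on the operator norm.

\begin{lemma}\label{l1}
Let $a,b$ be polynomials in $y,x,s$. There are polynomials $E(a),E(b)$ in $y,x$ representing $E_{\mc M}(a),E_{\mc M}(b)$, finitely many polynomials $c_i,d_i$ in $y,x$, and constants $\kappa(a,b,\epsilon)>0$ for $\epsilon>0$, with the following property. Put
$$\Delta_n(Z,Z')=\Big\la aZb-E(a)ZE(b)-\sum_i\tau_n(Zc_i)d_i,\ Z'\Big\ra.$$
If $X$ is a fixed regular sequence and $\epsilon>0$, then for all large $n$ and all nonzero $Z,Z'\in M_n$ with $\|Z\|_2,\|Z'\|_2\leq1$,
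\begin{equation}\label{one}
\mb P\big(|\Delta_n(Z,Z')|>\epsilon,\ \|S\|\leq3\big)\leq4\exp\big(-\kappa(a,b,\epsilon)\,n^2/\|Z\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $a,b$ are monomials and that $\|X\|\leq3$. Wick's formula writes $\mb E(aZb)$ as a sum over the pairings of equal letters $S_i$ in the word $aZb$. Each pairing contributes a power of $n^{-2}$, times a product of normalized traces, times one matrix product. The power is $n^0$ exactly when the pairing is noncrossing. The matrix $Z$ occurs once in each term, so the crossing pairings contribute $O(n^{-2})\|Z\|_2$ in $2$-norm.

In the noncrossing terms, replace each trace that does not contain $Z$ by its limit. This costs $o(1)\|Z\|_2$, because $X$ is regular. The pairings that join no letter of $a$ to a letter of $b$ then add up to $E(a)ZE(b)$. Here $E(a)$ is the sum over the noncrossing pairings of $a$, which is the usual formula for $E_{\mc M}(a)$. In every other noncrossing pairing $Z$ lies under an arc, hence inside a trace, and the term has the form $\tau_n(Zc_i)d_i$. Therefore $\mb E\Delta_n(Z,Z')\to0$, uniformly in $Z,Z'$.

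Let $F(S)=\la aZb,Z'\ra$ and $\widetilde F(S)=F(g(S))$. The facts recalled about $\|S\|$ show that $\mb E\widetilde F-\mb EF\to0$, uniformly in $Z,Z'$. Changing one letter at a time shows that $\widetilde F$ is $C\|Z\|$-Lipschitz for $\|\cdot\|_2$, where $C$ depends only on $a,b$. Since $\widetilde F=F$ when $\|S\|\leq3$, the claim follows from (\ref{conc}), applied to the real and imaginary parts of $\pm\widetilde F$.
\end{proof}

\begin{lemma}\label{l2}
For almost every $(X,S)$ and every $\omega$, the following holds. If $\xi\in L^2(\mc Q)\ominus L^2(\mc M)$ is singular for $\mc M$, then
\begin{equation}\label{free}
\la a\xi b,\xi\ra=\la E_{\mc M}(a)\xi E_{\mc M}(b),\xi\ra\qquad\forall a,b\in\wM.
\end{equation}
\end{lemma}

\begin{proof}
Fix a regular $X$. Consider monomials $a,b$, a rational $\epsilon\in(0,1)$, an integer $R\geq1$, and a rational two-sided polynomial $B$ such that
\begin{equation}\label{adm}
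8\|B\|_2^2\log(1+1/\epsilon)<\kappa(a,b,\epsilon)/R^2.
\end{equation}
Choose $\delta>\|B\|_2$ so that (\ref{adm}) remains true with $\delta$ in place of $\|B\|_2$. We estimate the covering numbers of
$$\Omega_n=\{Z\in M_n:\ \|Z\|\leq R,\ \|Z\|_2\leq1,\ \|BZ-Z\|_2\leq\epsilon\}.$$

As an operator on $L^2(M_n)$, $B$ satisfies
$$n^{-2}\,\mathrm{Tr}(B^*B)=(\tau_n\otimes\tau_n)(B^*B)\to\|B\|_2^2.$$
Hence, for large $n$, the spectral projection $\Pi$ of $|B|$ for $(1/2,\infty)$ has rank at most $4\delta^2n^2$. The operator $J=(1-B(1-\Pi))^{-1}$ has norm at most $2$, and
$$Z=JB\Pi Z+J(Z-BZ).$$
Thus $\Omega_n$ lies within $2\epsilon$ of the range $V$ of the linear map $JB\Pi$. The real dimension of $V$ is at most $8\delta^2n^2$.

Let $\Omega_n'$ be a maximal $6\epsilon$-separated subset of $\Omega_n$. The orthogonal projections of its points onto $V$ are $2\epsilon$-separated and lie in the unit ball. Comparing volumes gives
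\begin{equation}\label{net}
|\Omega_n'|\leq(1+1/\epsilon)^{8\delta^2n^2}.
\end{equation}

The net $\Omega_n'$ does not depend on $S$. By (\ref{one}), (\ref{adm}), (\ref{net}) and the Borel--Cantelli lemma, almost surely $|\Delta_n(Z,Z)|\leq\epsilon$ on $\Omega_n'$ for all large $n$. When $\|X\|,\|S\|\leq3$, the sesquilinear form $\Delta_n$ is bounded on $L^2(M_n)$ by a constant $C_0=C_0(a,b)$. So almost surely
\begin{equation}\label{unif}
\limsup_{n\to\infty}\ \sup_{Z\in\Omega_n}|\Delta_n(Z,Z)|\leq(1+12C_0)\epsilon.
\end{equation}
This is a Borel condition on $(X,S)$, and there are countably many choices of $a,b,\epsilon,R,B$. Hence almost every pair satisfies (\ref{unif}) for all choices obeying (\ref{adm}).

Fix such a pair, an ultrafilter $\omega$, and a singular unit vector $\xi\perp L^2(\mc M)$. By linearity and normality it is enough to prove (\ref{free}) for monomials $a,b$. Let $\Delta=\lim_\omega\Delta_n$, a form on $H_\omega$ bounded by $C_0$. Given $\epsilon$, choose $z\in\mc Q$ with $\|z\|_2<1$ and $\|z-\xi\|_2<\epsilon/4$, and then an integer $R\geq\|z\|$. By (\ref{sing}) there is a rational $B$ which satisfies (\ref{adm}), is a contraction on $L^2(\mc Q)$, and has $\|B\xi-\xi\|_2<\epsilon/4$.

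Then $\|Bz-z\|_2<\epsilon$, so $z$ has a representing sequence which lies in $\Omega_n$ for $\omega$-almost all $n$. By (\ref{unif}), $|\Delta(\xi,\xi)|\leq(1+13C_0)\epsilon$. Since $\epsilon$ is arbitrary, $\Delta(\xi,\xi)=0$. This is (\ref{free}), because $\xi$ is orthogonal to the $d_i$.
\end{proof}

For the next lemma we identify $\mc B(L^2(M_n))$ with $M_n\otimes M_n^o$, and we use two known results.

The first is due to U. Haagerup and S. Thorbj\o rnsen (\cite[Section 9]{HT}). Almost surely $\|p(X)\|\to\|p(x)\|$ for every polynomial $p$ with coefficients in a given exact $C^*$-algebra, the norms being minimal tensor norms. We apply it with coefficients in $C^*(x)\cong C^*(x)^o$, which is exact.

The second is J. Tropp's bound (\cite[Theorem 1.5]{Tr}). If the $A_k$ are $d\times d$ matrices and the $\gamma_k$ are independent standard real Gaussian variables, then
\begin{equation}\label{tropp}
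\mb P\Big(\Big\|\sum_k\gamma_kA_k\Big\|\geq t\Big)\leq2d\,e^{-t^2/2\sigma^2},
\end{equation}
where $\sigma^2=\max\{\|\sum_kA_k^*A_k\|,\|\sum_kA_kA_k^*\|\}$.

\begin{lemma}\label{l3}
Let $\mc P=\mb C$, let $T=T_0^*T_0$ for a two-sided polynomial $T_0$, and let $\lambda>\|T\|_{\min}$. Denote by $\Pi_n$ the spectral projection of $T(X)$ for $[\lambda,\infty)$. Then almost surely, for all monomials $a,b,c$ in $x$ and all $i$,
$$\|\Pi_n(aS_ib\otimes c)\Pi_n\|\to0,\qquad\|\Pi_n(c\otimes aS_ib)\Pi_n\|\to0.$$
\end{lemma}

\begin{proof}
The two claims are symmetric, and we prove the first. We begin by showing that almost surely
\begin{equation}\label{partial}
\|(\tau_n\otimes\id)\Pi_n\|=o(1/\log n).
\end{equation}
Put $q=\lfloor\sqrt{\log n}\rfloor$. The element $T^q$ is a linear combination of tensors of monomials of degree at most $Cq$, and the moduli of the coefficients add up to at most $C^q$. Here and below $C$ denotes constants independent of $n$.

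For a monomial $w$ of degree $m\geq1$, Wick's formula gives
$$\mb E|\tau_n(w(X))-\tau(w(x))|^2\leq3(2m)^mn^{-2}.$$
For $m\leq Cq$ this is $n^{-2+o(1)}$, and there are $n^{o(1)}$ such monomials. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely all these differences are eventually at most $n^{-1/4}$.

Let $T(x,X)$ be obtained by evaluating the left leg of $T$ at $x$ and the right leg at $X$. Choose $\lambda_0$ with $\|T\|_{\min}<\lambda_0<\lambda$. By \cite{HT}, almost surely $\|T(x,X)\|\leq\lambda_0$ for large $n$. Since $\Pi_n\leq\lambda^{-q}T(X)^q$, we get
\begin{align*}
\|(\tau_n\otimes\id)\Pi_n\|&\leq\lambda^{-q}\|(\tau\otimes\id)(T(x,X)^q)\|+C^qn^{-1/4}\\
&\leq(\lambda_0/\lambda)^q+C^qn^{-1/4}.
\end{align*}
This proves (\ref{partial}).

Now condition on $X$ and write $S_i=\sum_k\gamma_kG_k$, where the $G_k$ are self-adjoint and $\sum_kG_kZG_k=\tau_n(Z)1$. For $A\in M_n\otimes M_n^o$ one has
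$$\sum_k(G_k\otimes1)A(G_k\otimes1)=1\otimes(\tau_n\otimes\id)(A).$$
Put $A_k=\Pi_n(aG_kb\otimes c)\Pi_n$. The last identity shows that both $\sum_kA_k^*A_k$ and $\sum_kA_kA_k^*$ have norm at most
$$\|a\|^2\|b\|^2\|c\|^2\,\|(\tau_n\otimes\id)\Pi_n\|=o(1/\log n).$$
So the bound (\ref{tropp}), with $d=n^2$, is summable in $n$ for every $t>0$.
\end{proof}

\section{Applications}\label{s4}

Theorems \ref{t1} and \ref{t2} come from the same rotation argument, with Lemma \ref{l2} and Lemma \ref{l3}, respectively, controlling each step. Theorem \ref{t3} collects the consequences for Haar unitaries, including the conjecture (\ref{conj}). Two preliminary lemmas describe the end of the rotation and the effect of smoothing.

\begin{lemma}\label{l4}
Fix a regular $X$, an ultrafilter $\omega$, and a unit vector $\xi\in H_\omega\ominus L^2(\mc M)$. Let $K$ be the closed span of the vectors $a\xi b$, where $a,b$ are polynomials in $y,x,s$. For almost every $S$ the following statements are true:

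i) if $\xi\in L^2(\mc Q)$, then $K\perp L^2(\wM)$, and $K$ is induced from $\mc P$ as an $\mc M_{\pi/2}$-correspondence;

ii) if $\mc P=\mb C$, then $T(S)$ has norm at most $\|T\|_{\min}$ on $K$, for every two-sided polynomial $T$.
\end{lemma}

\begin{proof}
Represent $\xi$ by unit vectors $Z_n$, so that $\|Z_n\|\leq\sqrt n$. Apply (\ref{one}) to the pairs $(Z_n,Z_n)$ and $(1,Z_n)$. The bounds are summable in $n$, and $\xi$ is orthogonal to all polynomials in $y,x$. Hence, for almost every $S$ and all polynomials $a,b$,
\begin{equation}\label{end}
\la a\xi b,\xi\ra=\la E(a)\xi E(b),\xi\ra,\qquad\la a,\xi\ra=0.
\end{equation}

i) By normality, (\ref{end}) holds for all $a,b\in\wM$, with $E=E_{\mc M}$. The second equality gives $K\perp L^2(\wM)$. Let $W=W_{\pi/2}$, the span of $\mc M$ and of the reduced words that begin in $\mc M\ominus\mc P$. Freeness over $\mc P$ gives
\begin{equation}\label{red}
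E_{\mc M}(w'^*pw)=E_{\mc M}(w'^*E_{\mc P}(p)w)\qquad\forall p\in\mc M_{\pi/2}\ \ \forall w,w'\in W.
\end{equation}
The closed span $K_0$ of $W\xi W^*$ is a $\mc P$-correspondence, and it generates $K$ over $\mc M_{\pi/2}$. By (\ref{end}) and (\ref{red}) it satisfies (\ref{ind}). Hence $K\cong\Ind(K_0)$.

ii) Repeat this argument with polynomial letters only. Free semicircular elements satisfy no polynomial relation, so (\ref{red}) is then an identity of polynomials. We obtain
$$\la p\eta p',\eta'\ra=\tau(p)\tau(p')\la\eta,\eta'\ra$$
for polynomials $p,p'$ in $s$ and for $\eta,\eta'\in K_0$. Thus $K\cong L^2(\{s\}'')\otimes K_0\otimes L^2(\{s\}'')$, with $s$ acting on the outer factors.
\end{proof}

\begin{lemma}\label{l5}
For $T\in\mc M\odot\mc M^o$ and $t\geq0$ one has $\|(\phi_t\otimes\phi_t)(T)\|_{\mc P}\leq\|T\|_{\mc P}$.
\end{lemma}

\begin{proof}
Let $\cos\theta=e^{-t}$ and let $K$ be a $\mc P$-correspondence. On $\Ind(K)$, the operator $(\phi_t\otimes\phi_t)(T)$ is a compression of $(\alpha_\theta\otimes\alpha_\theta)(T)$ acting on $L^2(\wM)\otimes_{\mc P}K\otimes_{\mc P}L^2(\wM)$. By (\ref{dec}) and its adjoint, this last space is induced from $\mc P$ as an $\mc M_\theta$-correspondence.
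\end{proof}

\begin{theorem}\label{t1}
For almost every $X$ and every $\omega$, the $\mc M$-correspondence $L^2(\mc Q)\ominus L^2(\mc M)$ is weakly contained in a correspondence induced from $\mc P$. In particular, it is weakly contained in the coarse correspondence if $\mc P=\mb C$.
\end{theorem}

\begin{proof}
By rotation invariance, almost every $(X,S)$ has the following property: the conclusion of Lemma \ref{l2} holds for $(X_\theta,X_{\theta+\pi/2})$, for all $\theta\in\pi\mb Q$. By Fubini's theorem, almost every $X$ is regular and has this property together with almost every $S$. Fix such an $X$, an ultrafilter $\omega$, and a unit vector $\xi\in L^2(\mc Q)\ominus L^2(\mc M)$. Choose $S$ for which this property and Lemma \ref{l4} both hold, and let $K$ be as in that lemma.

Let $T=\sum_ja_j\otimes b_j\in\mc M\odot\mc M^o$ be self-adjoint, and put $L=\sum_j\|a_j\|\|b_j\|$. We will show that
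\begin{equation}\label{goal}
\la T\xi,\xi\ra\leq\|T\|_{\mc P}.
\end{equation}
Applied to elements of the form $T_0^*T_0$, this proves the theorem.

Fix $\delta>0$ and define self-adjoint operators on $K$ by
$$T_{\theta,t}=(\alpha_\theta\phi_t\otimes\alpha_\theta\phi_t)(T),\qquad A_\theta=\frac1\delta\int_0^\delta T_{\theta,t}\,dt.$$
Let $\mu(\theta)$ be the top of the spectrum of $A_\theta$. Lemmas \ref{l4} and \ref{l5} give
\begin{equation}\label{last}
\mu(\pi/2)\leq\|T\|_{\mc P}.
\end{equation}

Let $k\geq2$, $\beta=\pi/2k$ and $t_0=-\log\cos\beta\leq\beta^2$. Suppose that $\theta\in\pi\mb Q$ and $\mu(\theta)>\|T\|_{\mc P}$. As an $\mc M_\theta$-correspondence, $K$ is the direct sum of its singular part and a subcorrespondence of a multiple of the coarse one. Both summands reduce $A_\theta$. On the second, $A_\theta$ has norm at most $\|T\|_{\mc P}$, by Lemma \ref{l5}. Hence $\mu(\theta)$ is the supremum of $\la A_\theta\eta,\eta\ra$ over the unit vectors $\eta\in K$ that are singular for $\mc M_\theta$.

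Any such $\eta$ is orthogonal to $\mc M_\theta$, since $K\perp L^2(\wM)$. On $\mc M$ we have
$$E_{\mc M_\theta}\circ\alpha_{\theta+\beta}\circ\phi_t=\alpha_\theta\circ\phi_{t+t_0}.$$
So Lemma \ref{l2}, for the pair $(X_\theta,X_{\theta+\pi/2})$, gives $\la T_{\theta+\beta,t}\eta,\eta\ra=\la T_{\theta,t+t_0}\eta,\eta\ra$. Integrating in $t$, we obtain
$$\la A_{\theta+\beta}\eta,\eta\ra=\frac1\delta\int_{t_0}^{\delta+t_0}\la T_{\theta,t}\eta,\eta\ra\,dt\geq\la A_\theta\eta,\eta\ra-\frac{2L\beta^2}{\delta}.$$
We have proved the implication
\begin{equation}\label{step}
\mu(\theta)>\|T\|_{\mc P}\quad\Longrightarrow\quad\mu(\theta+\beta)\geq\mu(\theta)-2L\beta^2/\delta.
\end{equation}

By (\ref{last}) there is a least $j\in\{0,\ldots,k\}$ with $\mu(j\beta)\leq\|T\|_{\mc P}$. Applying (\ref{step}) at $\theta=0,\beta,\ldots,(j-1)\beta$ yields
$$\la A_0\xi,\xi\ra\leq\mu(0)\leq\|T\|_{\mc P}+\frac{2Lk\beta^2}{\delta}=\|T\|_{\mc P}+\frac{L\pi^2}{2k\delta}.$$
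Let $k\to\infty$ and then $\delta\to0$. Since $A_0\to T$ strongly as $\delta\to0$, this gives (\ref{goal}).
\end{proof}

\begin{theorem}\label{t2}
Let $\mc P=\mb C$. For almost every $X$, every $\omega$ and every two-sided polynomial $T_0$, the norm of $T_0(X)$ on $H_\omega\ominus L^2(\mc M)$ is at most $\|T_0\|_{\min}$.
\end{theorem}

\begin{proof}
By continuity we may take $T_0$ rational. Almost every $X$ is regular and has the following property together with almost every $S$: the conclusion of Lemma \ref{l3} holds for $(X_\theta,X_{\theta+\pi/2})$, for all $\theta\in\pi\mb Q$, all rational $T_0$ and all rational thresholds. Fix such an $X$, an ultrafilter $\omega$, and a unit vector $\xi\in H_\omega\ominus L^2(\mc M)$. Choose $S$ for which this property and Lemma \ref{l4} both hold, and let $K$ be as in that lemma.

Put $T=T_0^*T_0$ and fix rational numbers $\lambda_1>\lambda>\|T\|_{\min}$. Let $T_\theta$ be the operator $T(X_\theta)$ on $H_\omega$. The subspace $K$ reduces it; let $\mu(\theta)$ be the top of its spectrum on $K$. By Lemma \ref{l4}, $\mu(\pi/2)<\lambda_1$. Since $T$ is a polynomial, there is a constant $C$ such that
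$$\|T_{\theta+\beta}-T_\theta-\beta\dot T_\theta\|\leq C\beta^2\qquad\forall\theta,\beta.$$
The derivative $\dot T_\theta$ is a linear combination of operators $aS_i'b\otimes c$ and $c\otimes aS_i'b$, where $S'=X_{\theta+\pi/2}$ and $a,b,c$ are monomials in $X_\theta$.

Let $\beta=\pi/2k$. Suppose that $\theta\in\pi\mb Q$ and $\mu(\theta)>\lambda_1$. Choose a unit vector $\eta\in K$ in the spectral subspace of $T_\theta$ for $[\lambda_1,\infty)$, with $\la T_\theta\eta,\eta\ra\geq\mu(\theta)-\beta^2$. Take a continuous function $f$ that vanishes on $(-\infty,\lambda]$ and equals $1$ on $[\lambda_1,\infty)$. Then $\eta=f(T_\theta)\eta$. So $\eta$ is represented by vectors in the spectral subspaces of the matrix operators $T(X_\theta)$ for $[\lambda,\infty)$. Lemma \ref{l3} gives $\la\dot T_\theta\eta,\eta\ra=0$, and therefore
$$\mu(\theta+\beta)\geq\la T_{\theta+\beta}\eta,\eta\ra\geq\mu(\theta)-(C+1)\beta^2.$$

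As in the previous proof, $\|T_0(X)\xi\|^2\leq\mu(0)\leq\lambda_1+(C+1)k\beta^2$. Let $k\to\infty$, and then let $\lambda_1$ decrease to $\|T\|_{\min}=\|T_0\|_{\min}^2$.
\end{proof}

\begin{theorem}\label{t3}
Let $r\geq2$ and let $U=U^{(n)}$ be $r$-tuples of independent Haar unitaries in $M_n$. Almost surely, the following statements are true for every $T\in\mb C[\mb F_r]\odot\mb C[\mb F_r]^o$:

i) for every $\omega$, the correspondence $L^2(\mc Q)\ominus L^2(\mc L(\mb F_r))$ of the embedding defined by $U$ is weakly contained in the coarse correspondence;

ii) $\inf_D\limsup_n\|T(U)|_{V_D^\perp}\|\leq\|T\|_{\min}$; in particular, (\ref{conj}) holds;

iii) $\lim_n\|T(U)\|=\|T\|_{\ell^2(\mb F_r)}$, where $T$ acts on $\ell^2(\mb F_r)$ by left and right multiplication;

iv) if $T=T^*$ and $\lambda>\|T\|_{\min}$ is not an eigenvalue of $T$ on $\ell^2(\mb F_r)$, then for all large $n$ the operators $T(U)$ and $T$ have the same finite number of eigenvalues above $\lambda$, counted with multiplicity.
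\end{theorem}

\begin{proof}
Let $\mc P=\mb C$. We couple $U$ with $X$ as in \cite{CM}. Write $X_i=O_i\Lambda_iO_i^*$, where $\Lambda_i$ is diagonal with increasing entries and $O_i$ is an independent Haar unitary. Let $\Theta_i$ be an independent diagonal matrix, distributed as the eigenvalues of a Haar unitary ordered by their arguments in $[0,2\pi)$. Then the $U_i=O_i\Theta_iO_i^*$ are independent Haar unitaries.

Let $\psi(t)=\exp(2\pi iF(t))$, where $F$ is the distribution function of the semicircle law. The empirical distribution functions of $\Lambda_i$ and of $\arg\Theta_i$ converge uniformly, almost surely. Hence $\|U_i-\psi(X_i)\|\to0$. The elements $\psi(x_i)$ are free Haar unitaries, and they generate $\mc M$ because $\psi$ is injective on $(-2,2)$. Thus $U$ and $X$ define the same subalgebra of $\mc Q$.

i) This now follows from Theorem \ref{t1}.

ii) Approximate $\psi$ uniformly on $[-3,3]$ by polynomials. Theorem \ref{t2} then gives, for every $\omega$,
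\begin{equation}\label{haar}
\|T(U)|_{H_\omega\ominus\ell^2(\mb F_r)}\|\leq\|T\|_{\min}.
\end{equation}
If ii) failed, there would be $\epsilon>0$, integers $n_1<n_2<\cdots$, and unit vectors $Z_D\in M_{n_D}$ with $Z_D\perp V_D$ and $\|T(U)Z_D\|_2\geq\|T\|_{\min}+\epsilon$. Along an ultrafilter containing $\{n_D:D\geq1\}$, they would define a vector contradicting (\ref{haar}).

iii) The number $\lim_\omega\|T(U)\|$ is the norm of $T(U)$ on $H_\omega$, and $\ell^2(\mb F_r)$ is a reducing subspace. Since $\mc L(\mb F_r)$ is a factor, $\|\cdot\|_{\ell^2(\mb F_r)}$ is a $C^*$-norm on $\mc M\odot\mc M^o$, so it dominates $\|\cdot\|_{\min}$. By (\ref{haar}), $\lim_\omega\|T(U)\|=\|T\|_{\ell^2(\mb F_r)}$ for every $\omega$.

iv) By \cite{AO}, the essential norm of $T$ on $\ell^2(\mb F_r)$ is at most $\|T\|_{\min}$. So its spectral projection for $(\lambda,\infty)$ has finite rank $m$. By (\ref{haar}), $\lambda$ is outside the spectrum of $T(U)$ on $H_\omega$, and the spectral projection for $(\lambda,\infty)$ on $H_\omega$ also has rank $m$. Because of this gap at $\lambda$, that projection is the ultraproduct of the corresponding projections of the operators $T(U^{(n)})$. Their ranks thus equal $m$ for $\omega$-almost all $n$, and $\omega$ is arbitrary.
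\end{proof}

We end with the $1$-bounded entropy $h(\mc N:\mc M)$ of a diffuse subalgebra $\mc N\subset\mc M$ (\cite{H1}; see also \cite[Appendix]{HJK1}). We only need the meaning of the condition $h(\mc N:\mc M)\leq0$. For every finite self-adjoint tuple $z$ in $\mc N$ and all $\epsilon,\gamma>0$, there is a neighborhood $\mc O$ of the distribution of $(z,y,x)$ with the following property. For large $n$, the $z$-components of the microstates in $\mc O$, with a fixed operator norm cutoff, lie within $\epsilon$ of at most $e^{\gamma n^2}$ unitary orbits.

For $\mc P=\mb C$, the next statement is the known entropic form of the Peterson--Thom conjecture (\cite{H2}, \cite{BeC}, \cite{BC2}). The first step of the proof is the collapse argument of \cite{HJNS} and \cite{H2}.

\begin{corollary}\label{c1}
Let $\mc P$ be a Connes embeddable tracial von Neumann algebra with separable predual, and let $\mc M=\mc P*\mc L(\mb F_r)$, $1\leq r<\infty$. Every diffuse von Neumann subalgebra $\mc N\subset\mc M$ with $h(\mc N:\mc M)\leq0$ is amenable relative to $\mc P$.
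\end{corollary}

\begin{proof}
Fix $z$ and $\epsilon$ as above, and a tuple $f$ of polynomials with $\|f(y,x)-z\|_2<\epsilon$. The map $F(X)=f(Y,g(X))$ is $L$-Lipschitz for some $L$ independent of $n$. Take $\gamma<\epsilon^2/4L^2$ and the corresponding neighborhood $\mc O$. Approximate $z$ more closely by truncated polynomials. We see that, with probability tending to $1$, $F(X)$ is within $2\epsilon$ of the $z$-component of a microstate in $\mc O$.

So for large $n$ there is a single unitary orbit whose distance $d(X)$ from $F(X)$ is at most $3\epsilon$ with probability at least $\frac12e^{-\gamma n^2}$. By (\ref{conc}), $\mb Ed(X)\leq4\epsilon$. By (\ref{conc}) again, almost surely $d(X),d(S)\leq5\epsilon$ for large $n$. Hence $z$ and $\alpha_{\pi/2}(z)$ are unitarily conjugate in $\mc Q$ up to $12\epsilon$. Using countably many $z$ and $\epsilon$ and a diagonal argument, we find almost surely a unitary $w\in\mc Q$ with
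$$aw=w\alpha_{\pi/2}(a)\qquad\forall a\in\mc N.$$

View $L^2(\mc Q)$ as an $\mc M$-$\mc N$ correspondence, with $\mc N$ acting through $\alpha_{\pi/2}$. The closure of $\mc Mw$ is a copy of ${}_{\mc M}L^2(\mc M)_{\mc N}$. Apply Theorem \ref{t1} to the $2r$-tuple $(X,S)$, and apply (\ref{dec}) with $\theta=0$ both to $L^2(\wM)$ and to the induced correspondence given by that theorem. It follows that $L^2(\mc Q)$ is weakly contained in $L^2(\mc M)\otimes_{\mc P}K$ for some $\mc P$-$\mc N$ correspondence $K$. The same is then true of ${}_{\mc M}L^2(\mc M)_{\mc N}$. By \cite[Proposition 2.4]{PV}, this last condition is equivalent to the amenability of $\mc N$ relative to $\mc P$.
\end{proof}

\end{document}
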